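\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\e}{\varepsilon}
\newcommand\Ker{\operatorname{Ker}}
\newcommand\Cont{\operatorname{Cont}}
\newcommand\Diff{\operatorname{Diff}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Int{\operatorname{Int}}

\begin{document}

\title{An existence theorem for contact-contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an existence $h$-principle for contact-contact structures on closed
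manifolds: a splitting of the tangent bundle into two almost contact bundles is
homotopic to a contact-contact structure if and only if each summand is the
normal bundle of a contact Haefliger structure. In particular, every closed
parallelizable manifold of even dimension carries contact-contact structures of
all types. When both summands have rank at least three, the theorem holds in
relative form. We also show that the relative form fails for contact-symplectic
structures.
\end{abstract}

\maketitle

\section{Introduction}

A contact-contact structure of type $(h,k)$ on a manifold $M$ of dimension
$2h+2k+2$ consists of two cooriented hyperplane fields $\Ker\alpha$ and
$\Ker\beta$ with
$$
\alpha\land(d\alpha)^{h}\land\beta\land(d\beta)^{k}\neq 0\ ,\qquad
\alpha\land(d\alpha)^{h+1}=0\ ,\qquad \beta\land(d\beta)^{k+1}=0\ .
$$
Equivalently, $M$ is locally the product of two contact manifolds. Bande,
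Ghiggini and Kotschick~\cite{BGK} introduced these structures as a
generalization of the contact pairs of~\cite{BH}. They proved Gray stability for
deformations which fix the two characteristic foliations, and they built
four-dimensional examples from taut foliations. In this paper we settle the
existence problem for contact-contact structures, in the sense in which Thurston
settled it for foliations.

On open manifolds, Gromov~\cite{Gromov} and Haefliger~\cite{Haefliger} reduced
the existence of such locally homogeneous structures to homotopy theory. On
closed manifolds this was done by Thurston~\cite{Th74,Th76} for a single
foliation, and by Borman, Eliashberg and Murphy~\cite{BEM} for contact
structures and leafwise contact structures. These results together cover the
types $(h,0)$, see also~\cite{CPP}, because there one of the two foliations is a
line field and is automatically integrable. For $h,k\geq 1$ one has to integrate
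two complementary plane fields simultaneously, and to keep both holonomy
pseudogroups contact. Mutually transverse foliations of three-manifolds were
constructed in~\cite{Hardorp,ADN}. In higher dimensions the closest published
result is due to Meigniez~\cite{Meigniez}, who constructs a foliation
complementary to a given one except along certain Reeb components.

The formal counterpart of a contact-contact structure is a splitting of $TM$
into two almost contact bundles. If the splitting comes from a genuine
structure, then each summand is the normal bundle of a transversely contact
foliation, and hence of a contact Haefliger structure. We shall prove that
\emph{on a closed manifold this homotopy-theoretic condition, imposed on each
summand separately, is also sufficient} (Theorem~\ref{th:closed}). The condition
is vacuous for trivial bundles, so that every closed parallelizable manifold of
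even dimension carries contact-contact structures of all types. We give an
example showing that it cannot be omitted in general. For $h,k\geq 1$ the
theorem holds relative to a boundary (Theorem~\ref{th:rel}).

The proof begins as in~\cite{BEM}, by reducing the problem to filling the region
between two nearby hypersurfaces. We arrange that this region is a family of
contact problems depending on only two parameters. Overtwisted contact structures
solve these problems, at the cost of some curvature. As
in~\cite{Th74,Meigniez}, a simplicity theorem, here that of
Rybicki~\cite{Rybicki}, brings the curvature into a standard form. In
Section~\ref{s:filling} we remove it by a variant of Thurston's filling which
changes both foliations, using the convex hypersurfaces of Honda and
Huang~\cite{HH}. These steps require leaves that are overtwisted and have
some topology, and the main difficulty is to create such leaves in a Darboux
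chart. This cannot be done by changing one foliation at a time: as long as one of
them is a product, the other is a flat connection over a ball. In
Section~\ref{s:plug} we construct a plug from four singular modifications, each
of which supplies the topology needed to repair the next.

In Section~\ref{s:rigid} we turn to the contact-symplectic structures, which
were also introduced in~\cite{BGK}. We show that they admit no plugs, and that
the relative existence theorem is false for them. Our methods do not decide which
closed manifolds carry contact-symplectic structures or contact pairs.

\section{Preliminaries on contact connections}\label{s:prelim}

Everything is smooth, and all contact structures are cooriented. We set $p=2h+1$
and $q=2k+1$, and assume $h,k\geq 1$ unless otherwise stated. The spaces $\R^p$
and $\R^q$ carry their standard contact structures.

By the Darboux theorem, a contact-contact structure is the same thing as a pair
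of complementary, transversely contact foliations
$\FF=\Ker(\beta\land(d\beta)^k)$ and $\GG=\Ker(\alpha\land(d\alpha)^h)$, of
dimensions $p$ and $q$. An almost contact structure on a vector bundle of odd rank
is a cooriented hyperplane subbundle with a symplectic form, given up to
positive factors.

\begin{definition}
An almost contact-contact structure, or \emph{almost structure} for short, is a
splitting $TM=F\oplus G$ into subbundles of ranks $p$ and $q$, together with
almost contact structures on $TM/G\cong F$ and on $TM/F\cong G$. It is
\emph{genuine} on an open set if it is induced there by a contact-contact
structure. A \emph{deformation supported in $U$} is a homotopy of almost
structures which is constant outside a compact subset of $U$. A \emph{box} is an
open subset of $M$ identified, as an almost structure, with a product $P\times Q$
of contact manifolds of dimensions $p$ and $q$.
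\end{definition}

The complements of $F$ form an affine space. This gives the following fact, which
we shall use without further mention.

\begin{lemma}\label{l:affine}
If two almost structures have the same subbundle $F$, and the same almost contact
structures on $F$ and on $TM/F$, then they are joined by a homotopy which is
constant wherever they agree.
\end{lemma}

Let $\zeta_y$, $y\in Q$, be a family of contact structures on $P$. A
\emph{contact connection} is a complement $G$ to $TP$ in $T(P\times Q)$ whose
local parallel transport preserves the $\zeta_y$. If $\alpha$ is a one-form on
$P\times Q$ which defines $\zeta_y$ on each fiber, then the $d\alpha$-orthogonal
of $\zeta$ in $\Ker\alpha$ is a contact connection, and every contact connection
arises in this way. Thus a contact connection given near a closed set can always
be extended. If $Q$ is a contact manifold, then $F=TP$ and $G$ define an almost
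structure, which is genuine wherever $G$ is flat.

When $\zeta_y$ is independent of $y$, we shall use connections of the form
$G=\{v+A(v)\mid v\in TQ\}$, where $A$ is a one-form on $Q$ whose values are
contact vector fields supported in a fixed compact subset of $P$. We call $A$ a
\emph{connection form}, and write $\langle A\rangle$ for the almost structure. For
example, $A=b\otimes Z$ is flat wherever $db=0$, and off the support of $Z$. Let
$\Cont_0(P)$ be the identity component of the group of compactly supported
contactomorphisms. A gauge transformation $Q\to\Cont_0(P)$ carries
$\langle A\rangle$ to the almost structure of the transformed connection form.
All of this applies equally with the roles of $P$ and $Q$ exchanged.

We shall use three results from contact topology.

\begin{proposition}[\cite{BEM}]\label{p:BEM}
Let $U$ be a compact connected domain in a $p$-manifold $L$, and let
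$\zeta_\lambda$ be a family of almost contact structures on $L$ parametrized by a
square $\Delta$. Assume that the $\zeta_\lambda$ are contact outside a compact
subset of $\Int U$, and on all of $L$ for $\lambda$ near a closed set
$\Delta_0$. Assume also that they all restrict to the same overtwisted contact
structure on some ball in $\Int U$. Then the family is homotopic, relative to
$L\setminus U$ and to $\Delta_0$, to a family of contact structures.

Moreover, the contact structure of a Darboux ball is homotopic to an overtwisted
one through almost contact structures that are standard near the boundary.
\end{proposition}

This is~\cite[Theorem~1.2]{BEM} when the germ of $\zeta_\lambda$ along
$\partial U$ is independent of $\lambda$. The general case follows by induction
over the cells of a fine subdivision of $\Delta$, since Gray's argument makes this
germ constant over each cell; compare~\cite[Theorem~1.6]{BEM}.

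\begin{proposition}[\cite{Rybicki}]\label{p:Ryb}
For a connected contact manifold $L$ of dimension at least three, the group
$\Cont_0(L)$ is simple, and its universal cover $\widetilde{\Cont}_0(L)$ is perfect.
\end{proposition}

It follows that any element of $\widetilde{\Cont}_0(L)$ which does not lie over
the identity normally generates $\widetilde{\Cont}_0(L)$. Indeed, its normal
closure surjects onto $\Cont_0(L)$. The quotient by the normal closure is
therefore a quotient of the abelian group $\pi_1(\Cont_0(L))$, and it is perfect.

\begin{proposition}[\cite{Giroux,HH,EP}]\label{p:HH}
Every closed cooriented hypersurface in a contact manifold can be moved by a
$C^0$-small isotopy to a convex one, that is, to one which is transverse to a
contact vector field.
\end{proposition}

Finally, we need a way of lifting constructions from surfaces to contact
manifolds. For a surface $\Lambda$, remove the zero section from the vector bundle
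$T^*\Lambda\times\C^{h-1}$ and divide by the action
$(\mu,z)\mapsto(c^2\mu,cz)$ of the positive reals. The quotient $E(\Lambda)$ is
an $S^{p-2}$-bundle over $\Lambda$. It has a contact structure defined by the sum
of the canonical one-form of $T^*\Lambda$ and the radial Liouville form
$\lambda_0$ of $\C^{h-1}$. A local diffeomorphism $j$ of surfaces lifts to a
local contactomorphism $E(j)$. Accordingly, a vector field $Z$ lifts to a contact
vector field $\widehat Z$, and the lift preserves brackets. Forms on $\Lambda$
are pulled back to $E(\Lambda)$ without change of notation. When $E(\Lambda)$
occurs as the second factor of a product, it is formed with $k$ in place of $h$.

\begin{lemma}\label{l:embed}
There is a contact embedding $E(\R^2)\to\R^p$.
\end{lemma}
\begin{proof}
Identify $E(\R^2)$ with the hypersurface $\{|\mu|^2+|z|^2=1\}$ in
$\R^{2h+2}=\{(x,\mu,z)\}$, with contact form $\alpha=\mu\cdot dx+\lambda_0$. The
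Reeb flow $\psi_t$ fixes $\mu$, rotates $z$ and translates $x$ in the direction
of $\mu$. The function $H=\mu\cdot x$ satisfies $H\circ\psi_t=H+ct$, where
$c\in[0,1]$ is constant along orbits. Hence $e\mapsto\psi_{-H(e)/2}(e)$ is a
diffeomorphism. It pulls $\alpha$ back to $\alpha-\frac12dH$, which is the radial
Liouville form of $\R^{2h+2}$. Radial projection now embeds our hypersurface as
a proper open subset of the standard contact sphere, and the complement of a
point in this sphere is the standard $\R^p$.
\end{proof}

\section{Thurston's filling for contact-contact structures}\label{s:filling}

In this section we remove the curvature of certain contact connections.
Thurston~\cite[Section~4]{Th74} filled a hole whose monodromy rotates an annulus
by inserting Reeb components. These are not transverse to the fibers. We tilt the
fibers first, and the filling then becomes a flat connection.

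Let $T$ be a compact oriented surface of genus one with one boundary component. Fix a
non-separating annulus $\R/\Z\times[-2,2]\subset\Int T$ with coordinates
$(\varphi,w)$, and let $C$ be its interior. As the annulus does not separate, there is a closed
one-form $a$ with compact support in $\Int T$ which equals $d\varphi$ on $C$. Fix
also a vector field $X=u(w)\partial_\varphi$, where $u\not\equiv 0$ is supported
in $(-1,1)$.

Let $S$ be a closed convex hypersurface in a contact $q$-manifold $Q$. After
cutting off and rescaling, we have a compactly supported contact vector field $Y$
on $Q$ and a collar $S\times(-1,1)$, with second coordinate $t$, on which
$Y=\partial_t$. Let $\rho(t)$ vanish for $t\leq-\frac18$ and equal $1$ for
$t\geq\frac18$.

\begin{proposition}\label{p:model}
Let $b$ be a one-form on $Q$ which is closed outside $S\times[-\frac18,\frac18]$,
and which equals $\rho(t)b_S$ on the collar, for a closed one-form $b_S$ on $S$.
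Then the almost structure $\langle b\otimes\widehat X\rangle$ on
$E(\Int T)\times Q$ can be made genuine by a compactly supported deformation.

The resulting foliation $\FF$ is tangent to
$F_\e=\{v+\e a(v)Y\mid v\in TE(\Int T)\}$ for some $\e>0$, and the resulting
structure contains a box whose second factor is a closed manifold.
\end{proposition}
\begin{proof}
Let $G$ be the connection defined by $b\otimes\widehat X$. As $a$ is closed,
$F_\e$ is a flat contact connection over $E(\Int T)$ with fiber $Q$, and so is a
transversely contact foliation. If $v+\e a(v)Y$ lies in $G$, then
$v=\e a(v)b(Y)\widehat X$. Applying $a$, we see that $v=0$, provided that
$\e|a(X)b(Y)|<1$ everywhere. Fix such an $\e$. We deform $F_0$ to $F_\e$ through
these transversely contact foliations, keeping $G$ and the almost contact
structure on its normal bundle. This deformation has compact support. The new
almost structure is genuine wherever $G$ is integrable, in particular outside
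\begin{equation}\label{eq:bad}
E(\R/\Z\times\supp u)\times S\times[-\tfrac18,\tfrac18]\ .
\end{equation}
Over the collar $b(Y)=0$, so that $Y$ is tangent to $G$. Therefore, over the
collar, the almost contact structure on $F_\e$ is the pullback of the contact
structure of $E(\Int T)$ under the projection.

We now choose coordinates adapted to $F_\e$. The contact structure of the collar
is invariant under $\partial_t$, and so defines a contact structure on the closed
manifold $Q_0=S\times\R/\e\Z$. Let $R=(-1,1)\times(-2,2)$, with coordinates
$(r,w)$. For $\tau\in\R/\e\Z$ define a local diffeomorphism $j_\tau\colon R\to C$
by $j_\tau(r,w)=((r-\tau)/\e,w)$. Then
\begin{alignat*}{1}
E(R)\times Q_0&\longrightarrow E(C)\times S\times(-1,1)\\
(e,\sigma,\tau)&\longmapsto\big(E(j_\tau)(e),\sigma,r(e)\big)
\end{alignat*}
is a diffeomorphism, with $\tau=t-\e\varphi$. It identifies $F_\e$ with the
tangent bundle of the first factor, and the almost contact structures on $F_\e$
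and on its normal bundle with the contact structures of $E(R)$ and $Q_0$. In the
new coordinates $Y=\partial_\tau+\widehat{\partial_r}$, and the vector field
$\widehat X+\e uY$, which is tangent to $F_\e$, is $\widehat{\e u\partial_r}$.
Hence $G$ is spanned by
\begin{equation}\label{eq:G}
\partial_\tau+\widehat{\partial_r}\qquad\text{and}\qquad
v+\rho(r)\,b_S(v)\,\widehat{\e u\partial_r}\ ,\quad v\in TS\ .
\end{equation}

Choose a function $f$ on $R$ which vanishes on $[-\frac14,\frac14]\times[-1,1]$
and equals $1$ outside a compact set $K$. Replace $G$ by the contact connection
spanned by
\begin{equation}\label{eq:G'}
\partial_\tau+\widehat{f\partial_r}\qquad\text{and}\qquad
v+b_S(v)\,\widehat{\e\rho uf\partial_r}\ ,\quad v\in TS\ .
\end{equation}
Near any point of $R\setminus K$, either $u$ vanishes or $\rho$ is constant.
Thus~\eqref{eq:G} and~\eqref{eq:G'} agree outside the compact set
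$E(K)\times Q_0$, which contains~\eqref{eq:bad}. The connection~\eqref{eq:G'} is
flat, because $b_S$ is closed and
$$
[f\partial_r,\rho uf\partial_r]=\rho'uf^2\partial_r=0\ .
$$
The almost structure is therefore genuine everywhere. It contains the box
$E\big((-\frac14,\frac14)\times(-1,1)\big)\times Q_0$.
\end{proof}

The general case reduces to this model.

\begin{proposition}\label{p:flatten}
Let $L$ be a connected contact $p$-manifold containing a copy of $E(T)$. Let $D$
be an open two-disc, $\Sigma$ a closed $(q-2)$-manifold, and endow
$\Sigma\times D$ with any contact structure. Let $A$ be a connection form over
$D$ with fiber $L$, which is flat outside a compact subset of $D$, and pull it
back to $\Sigma\times D$. Then $\langle A\rangle$ can be made genuine by a
compactly supported deformation on $L\times\Sigma\times D$.
\end{proposition}
\begin{proof}
Choose a closed disc $D'\subset D$ whose interior contains the support of the
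curvature. Parallel transport along $\partial D'$ defines an element of
$\widetilde{\Cont}_0(L)$. The time-one map of $\widehat X$ is not the identity. By
the consequence of Proposition~\ref{p:Ryb} noted above, our element is thus a product of time-one flows of vector
fields $\pm(g_i)_*\widehat X$, with $g_i\in\Cont_0(L)$.

Choose disjoint open discs $D_i\subset\Int D'$, and join them to $\partial D'$ by
disjoint strips, in the order given by the product. Let $b_i$ be a one-form
supported in the union of $D_i$ and its strip, closed outside a compact subset of
$D_i$, with integral $\pm1$ along $\partial D'$. Near $\partial D'$, both $A$ and
$A'=\sum b_i\otimes(g_i)_*\widehat X$ are flat, and they have the same holonomy in
$\widetilde{\Cont}_0(L)$. Hence, near $\partial D'$, they differ by a
null-homotopic gauge transformation. Extend it over $D'$, and replace $A$ on $D'$
by the transform of $A'$. The new connection is flat outside compact subsets of
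the $D_i$, and over $D_i$ it is gauge equivalent to $b_i\otimes\widehat X$. We may
therefore assume that $A=b\otimes\widehat X$, with $db$ compactly supported.

Let $\gamma\subset D$ be a circle enclosing $\supp db$. By
Proposition~\ref{p:HH}, a small isotopy takes $\Sigma\times\gamma$ to a convex
hypersurface $S$. It bounds a compact domain, and has a collar, with $t$
increasing outwards, near which $b$ is closed. After adding a compactly supported
exact form to $b$, we have $b=b_S$ on the collar, for a closed form $b_S$ on $S$.
Now multiply $b$ by $\rho(t)$ on the collar, and by zero on the rest of the compact
domain. These changes of $b$ are compactly supported deformations, and
Proposition~\ref{p:model} completes the proof.
\end{proof}

\section{A plug for contact-contact structures}\label{s:plug}

Proposition~\ref{p:BEM} needs an overtwisted ball in the leaves of $\FF$, and
Proposition~\ref{p:flatten} needs a copy of $E(T)$. We now show that both can be
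created locally.

\begin{proposition}\label{p:plug}
There are a closed ball $B\subset\R^p$, a contact-contact structure on
$\R^p\times\R^q$ obtained from the product by a deformation supported in
$\Int B\times\R^q$, and a box $L\times O$ for this structure, such that:
\begin{itemize}
\item[(i)] $O$ is a non-empty open subset of $\R^q$, and the part of the box
outside $B\times\R^q$ is the obvious box $(\R^p\setminus B)\times O$;
\item[(ii)] $L$ is connected, and contains a copy of $E(T)$ and a closed
overtwisted ball, which are disjoint from each other and from $\R^p\setminus B$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: a singular structure.}
In the plane $\Pi=\R^2$ take open discs $\Pi_1$ and $\Pi_2$ with disjoint closures.
Let $K_i\subset\Pi_i$ be a union of six disjoint closed round discs. Let $Z_i$ be a
vector field supported in $\Int K_i$ whose flow rotates a smaller concentric disc
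in each component rigidly, through the angle $\pi$ in unit time. In each of
these smaller discs choose an open disc which is disjoint from its image under
the half turn, and let $D_i\subset K_i$ be the union of these six open discs. Join
the components of $D_i$ in pairs by three disjoint arcs in $\Pi_i$. Let $b_i$ be a
one-form supported near these arcs, which is closed outside a compact subset of
$D_i$ and is Poincar\'e dual to the arcs there. Its periods in $\Pi\setminus D_i$
are integers, and equal $\pm1$ around each component of $K_i$.

We deform the product structure of $E(\Pi)\times E(\Pi)$ in four disjoint blocks.
Here and below $\{i,j\}=\{1,2\}$.
\begin{itemize}
\item In $E(\Pi_i)\times E(\Pi_i)$ we replace $G$ by the connection
$b_i\otimes\widehat Z_i$, with the form on the second factor and the vector
field on the first.
\item In $E(\Pi_j)\times E(\Pi_i)$ we replace $F$ by the connection
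$b_j\otimes\widehat Z_i$, with the form on the first factor and the vector
field on the second.
\end{itemize}
Each change has compact support in its block. The resulting almost structure is
genuine outside compact subsets of the sets $E(K_i)\times E(D_i)$ and
$E(D_j)\times E(K_i)$.

\smallskip\noindent
\emph{Step 2: removing the singularities.}
The reduction of $[b_j]$ modulo $2$ defines a connected double cover
$\Lambda_j'$ of $\Pi_j\setminus K_j$. It has genus two, and is trivial near
$\partial\Pi_j$. On it $b_j=d\theta$ for a map $\theta\colon\Lambda'_j\to\R/2\Z$,
which we normalize to vanish on one of the two sheets near $\partial\Pi_j$. Attach
$\Pi\setminus\Pi_j$ to this sheet, and extend $\theta$ by zero. We obtain a
connected open surface $\Lambda_j$ of genus two which contains $\Pi_i$, and a local
diffeomorphism $\Lambda_j\to\Pi\setminus K_j$. Denote its lift by $x\mapsto\bar x$.

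For a component $D$ of $D_i$, consider the map
\begin{equation}\label{eq:emb1}
E(\Lambda_j)\times E(D)\longrightarrow E(\Pi\setminus K_j)\times E(K_i)\ ,\qquad
(x,y)\longmapsto\big(\bar x,\ \exp(\theta(x)\widehat Z_i)(y)\big)\ .
\end{equation}
It is well-defined because the flow of $Z_i$ has period $2$ on $D$. It is an open
embedding because $\theta$ differs by $1$ between the two sheets, and the half
turn displaces $D$. Over $\Pi_j$ it takes the first factor to the modified $F$.
Hence it pulls our almost structure back to
$\langle b_i\otimes\widehat Z_i\rangle$, where $Z_i$ is regarded as a vector field
on $\Pi_i\subset\Lambda_j$. Now $E(D)\cong S^{q-2}\times D$, and $E(\Lambda_j)$
contains a copy of $E(T)$. By Proposition~\ref{p:flatten}, a deformation supported
in the image of~\eqref{eq:emb1} makes the structure genuine there. This image
contains $E(K_i)\times E(D)$.

In the same way, for a component $D$ of $D_j$, the modification of $G$ in the
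block $E(\Pi_j)\times E(\Pi_j)$ gives an open embedding
\begin{equation}\label{eq:emb2}
E(D)\times E(\Lambda_j)\longrightarrow E(K_j)\times E(\Pi\setminus K_j)\ ,\qquad
(x,y)\longmapsto\big(\exp(\theta(y)\widehat Z_j)(x),\ \bar y\big)\ .
\end{equation}
Its image contains $E(D)\times E(K_i)$. In these coordinates $G$ is tangent to the
second factor, and $F$ is the connection $b_j\otimes\widehat Z_i$. Thus
Proposition~\ref{p:flatten} applies with the factors exchanged.

The targets of~\eqref{eq:emb1} and~\eqref{eq:emb2} lie over the four sets
$$
(\Pi\setminus K_2)\times K_1\ ,\quad(\Pi\setminus K_1)\times K_2\ ,\quad
K_1\times(\Pi\setminus K_1)\ ,\quad K_2\times(\Pi\setminus K_2)\ ,
$$
which are pairwise disjoint. Moreover, different components of $D_i$ lie in
different components of $K_i$. So all the images are disjoint, and we can perform
all the deformations at once. We obtain a genuine structure on
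$E(\Pi)\times E(\Pi)$ which is a compactly supported deformation of the product.
Using Lemma~\ref{l:embed}, we extend it to $\R^p\times\R^q$.

\smallskip\noindent
\emph{Step 3: the box.}
Fix a component $D$ of $D_1$. The deformation made in the image of~\eqref{eq:emb1} has compact
support, so there is an open ball $O_1\subset E(D)$ over which it is constant. Then
$E(\Lambda_2\setminus K_1)\times O_1$ is a box. Its union with the obvious box
$\big(\R^p\setminus E(K_1\cup\overline{\Pi}_2)\big)\times O_1$ is a box
$L_1\times O_1$. The manifold $L_1$ is connected. Since $\Lambda_2$ has genus
two, $L_1$ contains two disjoint copies $E_1$ and $E_2$ of $E(T)$.

Apply Proposition~\ref{p:model} in $\Int E_1\times O_1$, with $b=0$ and with $S$ a
small convex sphere. This produces a box $B_0\times Q_0$, where $B_0$ is a Darboux
ball and $Q_0$ is closed. Because $Q_0$ is closed, making $B_0$ overtwisted as in
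Proposition~\ref{p:BEM} is a compactly supported deformation. It ends at a genuine
structure, and does not change $\FF$.

The leaves of $\FF$ in $E_1\times O_1$ are covering spaces of $E_1$. Hence a closed
overtwisted ball in some $B_0\times\{z\}$ can be joined, by an embedded arc in its
leaf, to a point of $\partial E_1\times\{y_0\}$ for some $y_0\in O_1$. We stop the
arc when it first reaches $\partial E_1\times O_1$. The union of the ball and the
arc is compact and contractible, so $\FF$ has no holonomy along it. Thus, for a
small neighbourhood $O$ of $y_0$, the product structure near
$(L_1\setminus\Int E_1)\times O$ extends along the arc and over the ball. This
gives a box $L\times O$, where $L$ is a neighbourhood in the leaf of the union of
$L_1\setminus\Int E_1$, the arc and the ball. As $\partial E_1$ is connected, so is
$L$, and $L$ contains $E_2$. Any sufficiently large ball $B$ now has the required properties.
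\end{proof}

\begin{remark}\label{r:size}
Regard $\R^q$ as the Heisenberg group with its Carnot--Carath\'eodory metric. Left
translations and dilations are contactomorphisms. Let $Q$ be an open metric ball,
and $K\subset Q$ a compact set. We may assume that the plug is supported in
$\Int B\times Q$, and that $K\subset O\subset Q$. To see this, translate and shrink
the plug so that it is supported over $Q$ and so that $O\subset Q$ contains the center.
By cutting off the contact Hamiltonian of the dilations about the center, we find a
compactly supported contactomorphism of $Q$ moving $K$ into $O$, and we pull back
the plug by it. Similarly, a neighbourhood of $B$ can be placed in any contact
$p$-manifold.
\end{remark}

\section{The $h$-principle for contact-contact structures}\label{s:main}

A contact Haefliger structure on $M$ can be represented by a map from $M$ to a
manifold with a transversely contact foliation, see~\cite{Haefliger}. Its normal
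bundle is the pullback of the normal bundle of the foliation, and is an almost
contact bundle. This description may be taken as the definition.

\begin{definition}
Let $\WW_1$ and $\WW_2$ be transversely contact foliations of codimensions $p$ and
$q$ on manifolds $W_1$ and $W_2$, and let $\nu$ be the normal bundle of the
product foliation $\WW$ on $W=W_1\times W_2$. A \emph{formal solution} on $M$ is a
map $v\colon M\to W$ together with an isomorphism $\Phi\colon TM\to v^*\nu$. It is
\emph{holonomic} where $\Phi$ is induced by $dv$.
\end{definition}

A formal solution induces an almost structure, which is genuine on any open set
where the solution is holonomic. Here is the main result.

\begin{theorem}\label{th:rel}
Let $h,k\geq1$, and let $M$ be a compact manifold of dimension $2h+2k+2$. Any
almost contact-contact structure of type $(h,k)$ induced by a formal solution which
is holonomic near $\partial M$ is homotopic, relative to a neighbourhood of
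$\partial M$, to a contact-contact structure.
\end{theorem}

To prove this we need some terminology, modelled on~\cite{BEM}. Let $S$ be a closed
manifold of dimension $p+q-1$. A \emph{path} is a family $\s_\tau$,
$\tau\in[0,1]$, of germs along $S\times\{0\}$ of contact-contact structures on
$S\times\R$. Its \emph{trace} is the almost structure on $S\times[0,1]$ whose value
at $(z,\tau)$ is the value of $\s_\tau$ at $(z,0)$. The path is \emph{fillable} if
its trace is homotopic, relative to the boundary, to a genuine structure with germs
$\s_0$ and $\s_1$ along the two ends.

Fillability is preserved by concatenation, and by homotopies with fixed
endpoints. It is also preserved under pullback by a family of germs of
diffeomorphisms of $(S\times\R,S\times\{0\})$ respecting the coorientation. Indeed,
uniqueness of collars reduces this to families in $\Diff(S)$, and these define
diffeomorphisms of $S\times[0,1]$. So it makes sense to ask whether a path of
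cooriented closed hypersurfaces in a contact-contact manifold is fillable.

Suppose that $S\times(-\delta,\delta)$, with second coordinate $r$, carries a
contact-contact structure. For functions $f,g\colon S\to(-\delta,\delta)$, write
$f\to g$ if the linear path from the graph of $f$ to that of $g$ is fillable. This
relation is transitive, and can be tested as follows. Choose
$w\colon S\times[0,1]\to(-\delta,\delta)$ equal to $f$ and $g$ at the two ends, and
a positive function $c$ which equals $\partial_\tau w$ near the ends. Consider the
bundle isomorphism covering $(z,\tau)\mapsto(z,w(z,\tau))$ which is the
differential on $TS$, and sends $\partial_\tau$ to $c\,\partial_r$. It pulls the
given structure back to an almost structure on $S\times[0,1]$, which is genuine on
any open set where $c=\partial_\tau w$. This almost structure is the trace of a
path of collars of the graphs of the $w(\cdot,\tau)$. Hence $f\to g$ if it can be
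made genuine by a deformation supported in $S\times(0,1)$. In particular, $f<g$
implies $f\to g$.

We call the collar $S\times(-\delta,\delta)$ \emph{adapted} over an open set
$V\subset S$ if there is an embedding of $V\times(-\delta,\delta)$ into
$\R^p\times\R^q$, preserving the structures, of the form
$$
(z,r)\longmapsto\big(x'(z),\ r+H(z),\ y(z)\big)\ .
$$
Here $(x',x_p)$ are linear coordinates on $\R^p$, and $(x',y)$ identifies $V$ with
a product of open balls in $\R^{p-1}$ and $\R^q$. We also allow the same condition
with the two factors exchanged.

\begin{proposition}\label{p:local}
If the collar is adapted over $V$, and $f<g$ outside a compact subset of $V$, then
$f\to g$.
\end{proposition}
\begin{proof}
By symmetry we may assume that the embedding has the displayed form.

\smallskip\noindent
\emph{Step 1: a bounded number of moves.}
Let $\chi\colon V\to[0,1]$ have compact support and equal $1$ near $\{f\geq g\}$.
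For small $\e_0>0$ the function $\ell=\chi\cdot(g-f-2\e_0)$ satisfies
$f+\ell+\e_0<g$. So it is enough to prove $f\to f+\ell+\e_0$. All the functions
below will stay within $4\e_0$ of the interval between $f$ and $g$, and so for
small $\e_0$ their graphs lie in the collar. Over $V$ we measure heights by $x_p$
instead of $r$, that is, we replace $f$ by $f+H$. Choose a closed ball $D$ in the
range of $x'$, and a compact set $K$ in the range of $y$, with
$\supp\ell\subset\Int D\times K$.

For small $\varrho>0$ take a maximal $\varrho$-separated subset $\{y_i\}$ of $K$ in
the Carnot--Carath\'eodory metric, and let $Q_i$ be the open ball of radius
$2\varrho$ about $y_i$. These balls cover $K$. By volume comparison, they can be
coloured with $m$ colours so that balls of the same colour have disjoint closures,
where $m$ depends only on $q$. Put $\e=\e_0/m$. Since $\e$ does not depend on
$\varrho$, we can fix $\varrho$ so small that $f(x',y)$ and $\ell(x',y)$ vary by
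less than $\e/100$ as $y$ ranges over $\overline{Q}_i$, for all $i$ and all $x'\in D$.

Choose functions $\chi_i\geq0$ with compact support in $Q_i$, whose sum is at most
$1$ and equals $1$ on $K$. Let $\theta_j$ be the sum of the $\chi_i$ of colour at
most $j$, and set
$$
f_j=f+\theta_j\ell+j\e\ ,\qquad j=0,\dots,m\ .
$$
Then $f_0=f$ and $f_m=f+\ell+\e_0$. We fix $j$ and prove $f_{j-1}\to f_j$.

\smallskip\noindent
\emph{Step 2: reduction to two parameters.}
Let $\Delta=[0,1]^2$, and let $\kappa=(\theta_{j-1},\theta_j)$, a function of $y$ with
values in $\Delta$. Consider a ball $Q_i$ of colour $j$. Note that $\kappa$ maps
$\overline{Q}_i\setminus\supp\chi_i$ to the diagonal. Define
$$
\phi(x',s)=f(x',y_i)+s\,\ell(x',y_i)+(j-1)\e+\e/3\ .
$$
In Step~4 we shall choose a map $\pi\colon\Delta\to\Delta$, depending on $i$, and as
$C^0$-close to the identity as we wish. Write $\pi\circ\kappa=(s,t)$. Near
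$D\times\overline{Q}_i$ the functions
$$
f_-=\phi(x',s(y))\ ,\qquad f_+=\phi(x',t(y))+\e/3
$$
differ by less than $\e/10$ from $f_{j-1}+\e/3$ and $f_j-\e/3$ respectively. We do
this for all balls of colour $j$, and extend $f_-$ and $f_+$ over $S$ with the same
bounds. Then $f_{j-1}<f_-$ and $f_+<f_j$, so it suffices to prove $f_-\to f_+$.
Moreover, $f_-<f_+$ outside the supports of the functions $\chi_i\ell$ of colour
$j$, because there $f_j-f_{j-1}=\e$.

Let $N=D\times[0,1]$. For $\lambda=(s,t)\in\Delta$ choose functions $w_\lambda$ and
$c_\lambda>0$ on $N$, depending smoothly on $\lambda$, such that $w_\lambda$ equals
$\phi(\cdot,s)$ for $\tau=0$ and $\phi(\cdot,t)+\e/3$ for $\tau=1$. We can arrange
that $c_\lambda=\partial_\tau w_\lambda$ near $\partial N$, and on all of $N$ when
$\lambda$ is near the diagonal. Since $\ell$ vanishes near $\partial D$, we can also
take $w_\lambda$ independent of $\lambda$ near $\partial D\times[0,1]$. These
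functions pull the contact structure of $\R^p$ back to a family $\zeta_\lambda$ of
almost contact structures on $N$. Near $\partial N\times\Delta$, and over a
neighbourhood of the diagonal, the $\zeta_\lambda$ are contact, and the fibers of
$(x',\tau,\lambda)\mapsto(x',w_\lambda(x',\tau))$ define a flat contact connection
$\nabla$.

To test $f_-\to f_+$, we use $w_{\pi\kappa(y)}$ and $c_{\pi\kappa(y)}$ on each
$N\times\overline{Q}_i$ of colour $j$. We extend them over the rest of $S\times[0,1]$ with
$c=\partial_\tau w>0$, which is possible because $f_-<f_+$ there. It remains to make
the almost structure genuine by a deformation supported in each
$\Int N\times Q_i$. On this set $F=TN$, the normal bundle of $F$ carries the contact
structure of $Q_i$, and $N\times\{y\}$ carries $\zeta_{\pi\kappa(y)}$. Wherever
$\nabla$ is defined, $G$ is its pullback under $\pi\circ\kappa$.

\smallskip\noindent
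\emph{Step 3: making the fibers contact.}
Near $\partial D\times[0,1]$ the structure is a product over all of $Q_i$. We insert
there the plug of Proposition~\ref{p:plug}, with $\supp\chi_i\subset O\subset Q_i$
as in Remark~\ref{r:size}. Replacing the subset $\R^p\setminus B$ of $L$ by
$\Int N\setminus B$, we obtain a connected manifold, again denoted $L$, and an open
embedding of $L\times O$ into $N\times Q_i$. Its image contains all points at which the structure is
not genuine. Extend $\zeta_\lambda$ over the rest of $L$ by the contact structure
given by the plug, and $\nabla$ by the trivial connection. The description at the
end of Step~2 then holds on $L\times O$. Note that $L$, $\zeta_\lambda$ and $\nabla$
do not depend on $\pi$.

The complement of $E(T)$ in $L$ is connected, since $\partial E(T)$ is. In this
complement choose a compact connected domain $U$, whose interior contains the
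overtwisted ball and all points over which $\nabla$ is not everywhere defined. By
Proposition~\ref{p:BEM}, we can homotope the $\zeta_\lambda$ to contact structures,
without changing them outside $U$ or over a closed neighbourhood $\Delta_0$ of the
diagonal. Choose a contact connection for the new family which agrees with $\nabla$
outside $U$ and over $\Delta_0$, and call it $\nabla$ again. Its curvature
vanishes outside $U\times(\Delta\setminus\Delta_0)$.

\smallskip\noindent
\emph{Step 4: removing the curvature.}
Let $L_0\subset L$ be a connected, relatively compact open set containing $U$ and
$E(T)$. Subdivide $\Delta$ into small squares. If they are small enough, then those
meeting the diagonal lie in $\Delta_0$, and for each square $\square$ parallel
transport along the rays from its center is defined on $L_0$. This gives a fiberwise contact
embedding of $L_0\times\square$ into $L\times\square$, where $L_0$ carries the
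contact structure of the central fiber. For small squares its image
contains $U\times\square$, and the trajectories starting outside a compact subset
of $L_0$ miss $U$. As the curvature vanishes along these trajectories, $\nabla$ is
given on $L_0\times\square$ by a connection form $A_\square$, with support in a
compact subset of $L_0$.

The restriction of $\kappa$ to $Q_i$ is proper over the complement of the diagonal.
By Sard's theorem, inside each square disjoint from the diagonal there is an open disc
$D_\square$ whose closure consists of regular values. By Ehresmann's theorem its
preimage is a product $\Sigma_\square\times D_\square\subset\supp\chi_i$, with
$\Sigma_\square$ closed and possibly empty, on which $\kappa$ is the projection.

Now choose $\pi$ so that it maps each square to itself and, on the squares disjoint
from the diagonal, has rank at most one outside a compact subset of $D_\square$. To
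construct it, take the product of two monotone maps of $[0,1]$ which fix the subdivision
points and are constant near them. This has rank at most one near the edges.
Precompose it with a diffeomorphism which preserves the squares and expands each
$D_\square$ almost to the edges. For a fine subdivision $\pi$ is close to the
identity, as required in Step~2.

Pull back the homotopy of Step~3 and the new connection by $\pi\circ\kappa$. This
is a deformation which is constant outside $U\times\supp\chi_i$. The pullback of a
connection under a map of rank at most one is flat. Hence the resulting almost structure
is genuine outside compact subsets of the disjoint sets
$L_0\times\Sigma_\square\times D_\square$. On such a set it is
$\langle\pi^*A_\square\rangle$, and $L_0$ contains $E(T)$.
Proposition~\ref{p:flatten} makes it genuine there as well.
\end{proof}

\begin{lemma}\label{l:small}
For any contact-contact structure on $S\times(-\delta,\delta)$, we have $f\to g$
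whenever $f$ and $g$ are sufficiently $C^1$-small.
\end{lemma}
\begin{proof}
At each of its points, $S\times\{0\}$ is transverse to $\FF$ or to $\GG$. In the
first case, take a product of Darboux charts at this point, and linear coordinates on $\R^p$ such that
$\partial/\partial x_p$ is positively transverse to $S$ there. Extend this vector
field from a neighbourhood of the point to one transverse to all of $S$. Its flow
defines a collar of $S$ which is adapted near the point. The second case is
symmetric. So $S$ has a cover $V_1,\dots,V_m$, with a collar adapted over each $V_j$.

Let $\chi_j$ be a subordinate partition of unity, and for small $\e>0$ set
$$
f_j=f+(\chi_1+\dots+\chi_j)(g-f-m\e)+j\e\ .
$$
Then $f_0=f$, $f_m=g$, and $f_{j-1}<f_j$ outside $\supp\chi_j$. If $f$, $g$ and $\e$
are small, the linear path from $f_{j-1}$ to $f_j$ consists of hypersurfaces that
are also graphs in the $j$th collar. In that collar, too, the last graph lies above
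the first outside a compact subset of $V_j$. By Proposition~\ref{p:local} the path
is fillable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:rel}]
Transversality to $\WW$ is an open differential relation, invariant under
diffeomorphisms of the source. It therefore satisfies the relative and parametric
$h$-principles near polyhedra of positive codimension~\cite{Gromov,EM}. We first
make the formal solution holonomic near the codimension one skeleton of a
triangulation, and near the barycenters of the top simplices, relative to a
neighbourhood of $\partial M$. What remains are finitely many disjoint regions
$S\times[0,1]$, with $S$ a sphere, near whose boundaries the solution is holonomic.

For such a region, restrict the solution to neighbourhoods of the spheres
$S\times\{\tau\}$, and translate. This gives a family of formal solutions near
$S\times\{0\}\subset S\times\R$, holonomic for $\tau$ near $0$ and $1$. By the
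parametric $h$-principle it is homotopic, relative to the ends, to a family of maps
$v_\tau\colon S\times(-\delta,\delta)\to W$ transverse to $\WW$. Let $\s_\tau$ be the
induced structures. The almost structure on $S\times[0,1]$ is homotopic, relative to
the boundary, to the trace of the path $\s_\tau$. So we have to show that this path
is fillable.

The pullback of $\WW$ to $S\times(-\delta,\delta)\times[0,1]$ is a one-dimensional
foliation transverse to the levels of $\tau$. For $\tau$ near any given $\tau_0$, its
holonomy gives embeddings $\psi_\tau$ of a neighbourhood of $S\times\{0\}$ into
$S\times(-\delta,\delta)$, such that $\psi_{\tau_0}$ is the inclusion and
$\s_\tau=\psi_\tau^*\s_{\tau_0}$. Thus, near $\tau_0$, our path is a path of
$C^1$-small graphs for the fixed structure $\s_{\tau_0}$. By Lemma~\ref{l:small}, its
restriction to any interval close to $\tau_0$ is fillable. The theorem follows by
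compactness and concatenation.
\end{proof}

For closed manifolds we obtain a criterion valid for all types.

\begin{theorem}\label{th:closed}
Let $h,k\geq0$. An almost contact-contact structure $TM=F\oplus G$ of type $(h,k)$ on
a closed manifold is homotopic to a contact-contact structure if and only if each of
the almost contact bundles $F$ and $G$ is isomorphic to the normal bundle of a
contact Haefliger structure.
\end{theorem}
\begin{proof}
For a genuine structure, $F$ and $G$ are the normal bundles of $\GG$ and $\FF$, so the
condition is necessary. Conversely, the condition says that the almost structure is
induced by a formal solution, and for $h,k\geq1$ we apply Theorem~\ref{th:rel}.

The remaining cases follow from known results. For $h=k=0$ every almost structure is
genuine. If $k=0<h$, then $F$ is homotopic to a foliation by~\cite{Th76}, and the
leafwise almost contact structure is homotopic to a leafwise contact structure
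by~\cite[Theorem~1.5]{BEM}. Let $\beta$ define the foliation, and let $\alpha$ be any
extension of a leafwise contact form. These forms define a contact-contact structure,
which is in the right homotopy class by Lemma~\ref{l:affine}. The case $h=0<k$ is symmetric.
\end{proof}

\begin{remark}
The theorems control the homotopy class of the almost structure. We do not claim that
the two foliations are concordant to the given Haefliger structures.
\end{remark}

\begin{example}
A trivial almost contact bundle is the normal bundle of the Haefliger structure given
by a constant map. Hence on a closed parallelizable manifold of even dimension, every
framing defines an almost structure of each type, and each of these is homotopic to
a genuine one. This applies to all products of two odd-dimensional spheres.

By contrast, a contact pair of type $(h,k)$ in the sense of~\cite{BH} forces
$b_{2h+1}(M)\neq0$, because then $\alpha\land(d\alpha)^h$ and $\beta\land(d\beta)^k$ are
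closed and their product is a volume form. Thus $S^1\times S^5$ and $S^3\times S^7$
have contact-contact structures of types $(1,1)$ and $(2,2)$ respectively, but no
contact pairs of these types.
\end{example}

\begin{example}
An almost structure of type $(1,1)$ on a closed six-manifold is a splitting
$TM=(\xi_1\oplus\R)\oplus(\xi_2\oplus\R)$ with complex line bundles $\xi_i$. Suppose
that $c_1(\xi_i)^3=0$ for $i=1,2$. Then $\xi_i^{\oplus3}$ has a nowhere vanishing section, and so
$\xi_i$ is pulled back from $\C P^2$. By a theorem of McDuff~\cite{McDuff}, see
also~\cite[Section~5]{LM}, every almost contact bundle of rank three over a
four-manifold is the normal bundle of a contact Haefliger structure. Hence the
splitting is homotopic to a contact-contact structure.
\end{example}

Our last example shows that the condition in Theorem~\ref{th:closed} is not automatic.

\begin{example}
Let $M=\C P^4\times (S^1)^4$, and let $\xi$ be the pullback of the hyperplane bundle. Then
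$TM\cong(\xi\oplus\R)\oplus(\xi^{\oplus4}\oplus\R)$, which gives an almost structure of
type $(1,4)$. The first summand has rank three, and $p_1(\xi\oplus\R)^2\neq0$ in
$H^8(M;\R)$. By Bott's vanishing theorem~\cite{Bott} it is not the normal bundle of a
foliation. So this almost structure is not homotopic to a genuine one.
\end{example}

\section{Rigidity of contact-symplectic structures}\label{s:rigid}

A contact-symplectic structure of type $(h,k)$ in the sense of~\cite{BGK} consists of a
hyperplane field $\Ker\alpha$ and a closed two-form $\eta$ such that
$\alpha\land(d\alpha)^h\land\eta^k$ is a volume form, $\alpha\land(d\alpha)^{h+1}=0$ and
$\eta^{k+1}=0$. The leaves of $\FF=\Ker\eta$ are contact, and those of
$\GG=\Ker(\alpha\land(d\alpha)^h)$ are symplectic. The closed form $\eta^k$ controls the
volume of the latter, and this rules out plugs.

\begin{theorem}\label{th:rigid}
Let $h,k\geq1$, and let $B\subset\R^{2h+1}$ and $B'\subset\R^{2k}$ be closed balls. Every
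contact-symplectic structure on $B\times B'$ which agrees with the standard product
near the boundary is diffeomorphic to the standard product.
\end{theorem}
\begin{proof}
For $x\in B$ let $L_x$ be the leaf of $\GG$ containing $\{x\}\times\partial B'$. The set
of those $x$ for which $L_x$ is a compact ball contains a neighbourhood of $\partial B$,
and is open by Reeb stability. We show that it is closed.

Measure volumes in the leaves by $\eta^k$, and let $V$ be the volume of $B'$. As $\eta$ is
exact and standard near the boundary, Stokes's theorem shows that a compact leaf with $m$ boundary components has volume
$mV$. Suppose that $x_n\to x$, and that the $L_{x_n}$ are balls. Up to an arbitrarily
small loss of volume, a compact connected domain in $L_x$ can be cut down to a compact
simply connected one meeting $\{x\}\times\partial B'$. For large $n$ this lifts along
$\FF$ to $L_{x_n}$, injectively and preserving $\eta$. Hence $L_x$ has volume at most $V$.
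The plaques of a suitable finite atlas have volumes bounded below, so $L_x$ is compact,
and its volume is exactly $V$.

It follows that, for large $n$, these lifts account for all but an arbitrarily small
part of the volume of $L_{x_n}$. A point of $L_{x_n}$ outside a fixed tubular
neighbourhood of $L_x$ would contribute a definite amount of additional volume. So $L_{x_n}$
lies in this neighbourhood, and covers $L_x$ by projection along $\FF$. The volumes are
equal, and therefore the covering has one sheet. Thus $L_x$ is a ball.

All the $L_x$ are therefore balls. By Reeb stability their union is open and closed, and
$\GG$ is a fibration over $B$. The foliation $\FF$ is tangent to $B\times\partial B'$, and
so is a complete flat connection for this fibration. As $B$ is simply connected, parallel
transport from a fiber over $\partial B$ gives a diffeomorphism taking the product
foliations to $\FF$ and $\GG$. It is the identity on that fiber and near
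$B\times\partial B'$. Since $\eta$ and $\Ker\alpha$ are invariant under the holonomies of $\FF$
and $\GG$ respectively, it identifies them with the standard ones.
\end{proof}

In particular, the leaves of $\FF$ in Theorem~\ref{th:rigid} are never overtwisted. On the
other hand, by Gromov's $h$-principle~\cite{EM} an overtwisted ball has a contact immersion
into $\R^{2h+1}$. Its product with an embedding of a ball in $\R^{2k}$ defines a
holonomic solution, with target $\R^{2h+1}\times\R^{2k}$, on a small box in the interior of
$B\times B'$. We may take it to preserve the orientation, and it then extends to a formal
solution which is the inclusion near the boundary. By Theorem~\ref{th:rigid}, the region
between the small box and the boundary cannot be filled by a contact-symplectic
structure. Thus the analogue of Theorem~\ref{th:rel} fails for contact-symplectic
structures of every type $(h,k)$ with $h,k\geq1$.

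\bigskip

\begin{thebibliography}{99}

\bibitem{ADN}
M.~Asaoka, E.~Dufraine and T.~Noda, \emph{Homotopy classes of total foliations},
Comment. Math. Helv. \textbf{87} (2012), 271--302.

\bibitem{BGK}
G.~Bande, P.~Ghiggini and D.~Kotschick, \emph{Stability theorems for symplectic and
contact pairs}, Int. Math. Res. Not. \textbf{2004}, no.~68, 3673--3688.

\bibitem{BH}
G.~Bande and A.~Hadjar, \emph{Contact pairs}, Tohoku Math. J. \textbf{57} (2005), 247--260.

\bibitem{BEM}
M.~S.~Borman, Y.~Eliashberg and E.~Murphy, \emph{Existence and classification of
overtwisted contact structures in all dimensions}, Acta Math. \textbf{215} (2015), 281--361.

\bibitem{Bott}
R.~Bott, \emph{On a topological obstruction to integrability}, Proc. Sympos. Pure Math.
\textbf{16}, Amer. Math. Soc. 1970, 127--131.

\bibitem{CPP}
R.~Casals, \'A.~del Pino and F.~Presas, \emph{$h$-principle for $4$-dimensional contact
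foliations}, arXiv:1406.7238.

\bibitem{EM}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud.
Math. \textbf{48}, Amer. Math. Soc. 2002.

\bibitem{EP}
Y.~Eliashberg and D.~Pancholi, \emph{Honda--Huang's work on contact convexity revisited},
in \emph{Essays in Geometry}, EMS Press 2023; arXiv:2207.07185.

\bibitem{Giroux}
E.~Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. \textbf{66}
(1991), 637--677.

\bibitem{Gromov}
M.~Gromov, \emph{Stable mappings of foliations into manifolds}, Izv. Akad. Nauk SSSR Ser.
Mat. \textbf{33} (1969), 707--734.

\bibitem{Haefliger}
A.~Haefliger, \emph{Homotopy and integrability}, in \emph{Manifolds -- Amsterdam 1970},
Lecture Notes in Math. \textbf{197}, Springer 1971, 133--163.

\bibitem{Hardorp}
D.~Hardorp, \emph{All compact orientable three dimensional manifolds admit total
foliations}, Mem. Amer. Math. Soc. \textbf{26} (1980), no.~233.

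\bibitem{HH}
K.~Honda and Y.~Huang, \emph{Convex hypersurface theory in contact topology},
arXiv:1907.06025.

\bibitem{LM}
F.~Laudenbach and G.~Meigniez, \emph{Haefliger structures and symplectic/contact
structures}, arXiv:1502.06578.

\bibitem{McDuff}
D.~McDuff, \emph{Applications of convex integration to symplectic and contact geometry},
Ann. Inst. Fourier \textbf{37} (1987), 107--133.

\bibitem{Meigniez}
G.~Meigniez, \emph{Quasi-complementary foliations and the Mather--Thurston theorem},
Geom. Topol. \textbf{25} (2021), 643--710.

\bibitem{Rybicki}
T.~Rybicki, \emph{Commutators of contactomorphisms}, Adv. Math. \textbf{225} (2010),
3291--3326.

\bibitem{Th74}
W.~Thurston, \emph{The theory of foliations of codimension greater than one}, Comment.
Math. Helv. \textbf{49} (1974), 214--231.

\bibitem{Th76}
W.~Thurston, \emph{Existence of codimension-one foliations}, Ann. of Math. \textbf{104}
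(1976), 249--268.

\end{thebibliography}

\end{document}
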